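\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[width=15cm,height=21cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\kq}{\mathbf{kq}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\MU}{\mathbf{MU}}
\newcommand{\MZ}{\mathbf{M}\mathbb{Z}}
\newcommand{\KM}{\mathbf{K}^{\mathsf{M}}}
\newcommand{\KMW}{\mathbf{K}^{\mathsf{MW}}}
\newcommand{\km}{\mathbf{k}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
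\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sq}{\mathsf{Sq}}
\newcommand{\Top}{\mathsf{top}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\rl}{[\rho^{-1}]}

\title{\bf The third, fourth and fifth stable homotopy groups of motivic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every field of characteristic not two, we determine the kernel of the unit map from the motivic sphere to very effective hermitian $K$-theory on the $3$-, $4$- and $5$-line. No prime is inverted and nothing is completed. On the $3$-line the answer is given by generators and relations, and on the other two lines by an explicit filtration.
\end{abstract}

{\footnotesize\tableofcontents}

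\section{Introduction}

The $k$-line of the motivic sphere spectrum over a field $F$ is the graded group $\pi_k\unit=\bigoplus_n\pi_{n+k,n}\unit$. Morel \cite{Morel} proved that it vanishes for $k<0$ and is the Milnor-Witt $K$-theory of $F$ for $k=0$. R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{RSO1,RSO2} determined the next two lines by comparison with very effective hermitian $K$-theory $\kq$. Write $u\colon\unit\to\kq$ for the unit map and
\[ \N_{t,w}=\ker(u\colon\pi_{t,w}\unit\to\pi_{t,w}\kq). \]
In characteristic different from two, and with the exponential characteristic inverted, they show
\begin{equation}\label{eq:rso}
\N_{n+1,n}\cong\KM_{2-n}/24,\qquad \N_{n+2,n}\cong H^{1-n,2-n}/24\oplus\KM_{4-n}/2 .
\end{equation}

Work on the higher lines concerns completions and localizations. Over $\RR$, the $2$-complete $k$-line was computed by Dugger and Isaksen \cite{DIreal} for $k\leq3$ and by Belmont and Isaksen \cite{BI} for $k\leq 11$. Wilson and {\O}stv{\ae}r \cite{WO} treat finite fields. Bachmann, Burklund and Xu \cite{BBX} describe the $(\ell,\eta)$-complete stems of a large class of fields in terms of synthetic stems. Bachmann and Hopkins computed the $\eta$-periodic stems \cite{BHeta} and the $p$-complete stems in characteristic $p$ \cite{BHchar}.

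We continue \eqref{eq:rso} by three lines, integrally and over all fields of characteristic not two. Put $\km=\KM/2$. We write $\km/\rho^r$ and $\km[\rho^r]$ for the cokernel and kernel of multiplication by $\rho^r$, and $\bar y$ for the mod $2$ reduction of a class $y$. Let $\alpha$ generate $\pi_{4,2}\kq\cong\ZZ$.

\begin{theorem}\label{thm:45}
Let $F$ be a field of characteristic not two. For every integer $n$ there are natural exact sequences
\begin{gather*}
0\to \mathsf C^4_n\oplus\frac{\pi_{n-3,n-4}\kq}{240}\to\N_{n+4,n}\to H^{-1-n,2-n}/24\to0,\\
0\to \mathsf C^5_n\oplus\frac{\pi_{n-2,n-4}\kq}{240\,u(\pi_{n-2,n-4}\unit)+504\,\KM_{6-n}\alpha}\to\N_{n+5,n}\to \frac{\{y\in H^{-2-n,2-n}:\rho^4\bar y=0\}}{24H^{-2-n,2-n}}\to0.
\end{gather*}
The groups $\mathsf C^4_n$ and $\mathsf C^5_n$ have natural filtrations with the following quotients.
\begin{center}
\begin{tabular}{lll}
\hline
class & $\mathsf C^4_n$ & $\mathsf C^5_n$\\ \hline
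$\nu^2$ & $(\km/\rho^4)_{2-n}$ & $\km[\rho^3]_{1-n}$\\
$\bar\nu$ & $(\km/\rho^3)_{4-n}$ & $\km[\rho^2]_{3-n}$\\
$\nu^3$ & $(\km/\rho^2)_{5-n}$ & $(\km/\rho^2)_{4-n}$\\
$\beta_1$ & $\KM_{6-n}/3$ & $H^{5-n,6-n}(F;\ZZ/3)$\\
$\alpha_1\beta_1$ & $0$ & $\KM_{8-n}/3$
\end{tabular}
\end{center}
\end{theorem}

The hermitian groups in these sequences lie on the $1$- and $2$-line of $\kq$, which are computed in \cite[\S2]{RSO2}. By that computation and Bott periodicity, $\pi_{n+5,n}\kq=0$ for $n\geq6$. Hence $\pi_{n+5,n}\unit=0$ for $n\geq 9$, and
\[ \pi_{13,8}\unit\cong\ZZ/3,\qquad \pi_{12,7}\unit\cong F^\times/3,\qquad \pi_{11,6}\unit\cong\ZZ/504\oplus\KM_2(F)/3. \]

On the $3$-line we also solve the extension problems in the kernel. Let $\Pi$ be the $\KMW$-module with generators $\omega,\xi,\sigma,\varepsilon$ of bidegrees $(3,0)$, $(6,3)$, $(7,4)$, $(8,5)$ and relations
\begin{equation}\label{eq:Pi}
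\begin{gathered}
24\omega=0,\qquad(24+108\h)\sigma=0,\qquad \h\xi=\h\varepsilon=0,\\
\eta\omega=\rho^2\xi,\qquad\eta\xi=\rho\varepsilon,\qquad\eta^2\varepsilon=\eta^3\sigma.
\end{gathered}
\end{equation}
A generator of $H^{0,2}(F;\ZZ/24)$ identifies $\bigoplus_jH^{j,j+2}(F;\ZZ/24)$ with $\KM/24$, or with its $2$-primary part in characteristic three. Let $\Pi'\subset\Pi$ consist of the elements whose image in $\Pi/(\xi,\sigma,\varepsilon)=\KM/24$ is the reduction of an integral class. Let $J\subset\KMW$ be the ideal of those $x$ for which $\tau^4\bar x$ is the reduction of an integral class.

\begin{theorem}\label{thm:3}
For every field of characteristic not two there is an isomorphism of $\KMW$-modules
\[ \textstyle\bigoplus_n\N_{n+3,n}\cong\Pi'/3J\rho^4\omega . \]
\end{theorem}

The relations \eqref{eq:Pi} are modelled on those found over $\RR$ in \cite{DIreal}. We do not treat characteristic two, and we leave the extensions in Theorem \ref{thm:45} open. Our method stops at the $5$-line, because the splitting in Proposition \ref{prop:split} is obstructed by $\sigma^2$ on the $6$-line.

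The proof separates the $\alpha$-family from the remaining slices by means of the connective image of $J$ spectrum of \cite{BHeta}. From \cite{RSO1,RSO2} we take the idea of evaluating differentials on module generators defined over small fields, and from \cite{DIreal} the idea of forcing differentials by inverting $\rho$. The main difficulty is at the prime $2$ in characteristic zero, where the Galois action on odd Tate twists is not cyclic and such generators are not available. Lemma \ref{lem:odd} replaces them by suitable lifts to Moore spectra.

\vspace{0.1in}
\begin{tabular}{l|l}
$F_0$ & the prime field of $F$\\
$\f_q$, $\s_q$, $\tilde\f_q$ & effective cover, slice, very effective cover\\
$\rho$, $\h$ & $[-1]$ and $2+\rho\eta$ in $\KMW$; $\h\rho=\h\eta=0$, $\h^2=2\h$\\
$H^{s,w}$ & integral motivic cohomology of $F$\\
$H_m$, $H_m(N)$ & $\pi_m\MZ=\bigoplus_jH^{j,j+m}$ and $\pi_m(\MZ/N)$; $H_m(2)=\km\tau^m$\\
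$M_N$ & the Moore spectrum $\unit/\h^N$, with $\s_0M_N=\MZ/2^N$\\
$i$, $\partial$ & the maps $X\to X/x\to\Sigma X$\\
$\Ext^{s,t}$ & $\Ext^{s,t}_{\MU_*\MU}(\MU_*,\MU_*)$
\end{tabular}
\vspace{0.1in}

An element of $\pi_{s,w}X$ has \emph{stem} $s$ and \emph{degree} $s-w$, and $\pi_kX$ is the $\KMW$-module of elements of degree $k$. We put $\N_k=\bigoplus_n\N_{n+k,n}$. Spectra and maps are defined over $F_0$, and $\pi_{s,w}X(L)$ denotes the homotopy group over an extension $L$. Induced maps commute with transfers. We use the norm residue theorem \cite{Voe}, the description of $\KMW$ as a fiber product of $\KM$ and the powers of the fundamental ideal \cite{Morel,OVV}, and the structure of the motivic Steenrod algebra \cite{HKO} without further comment.

\section{Adams operations on very effective hermitian $K$-theory}

It suffices to prove the theorems after localization at each prime $p$, since the answers are torsion. For odd $p$, every spectrum splits into a plus part, where $\eta=\rho=0$, and a minus part, where $\eta$ and $\rho$ are invertible and $\h=0$. Two cases follow from the literature.

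\begin{lemma}
Theorems \ref{thm:45} and \ref{thm:3} hold on minus parts, and after localization at the characteristic.
\end{lemma}
\begin{proof}
By \cite{Bret}, the minus part of $\pi_k\unit[\frac12]$ is $\pi_k^s\otimes W(F)[\frac12,\eta^{\pm1}]$. This is $W(F)/3[\eta^{\pm1}]$ for $k=3$, which is also the minus part of $\Pi$, and it is zero for $k=4,5$. The minus part of $\pi_k\kq$ vanishes for $k=1,2,3$. This proves the first claim.

Now localize at the characteristic $p>2$. By \cite{BHchar}, $\pi_{*,*}\unit^\wedge_p\cong\Ext\otimes(\KM)^\wedge_p$. By \cite{GL}, $\KM$ is torsion free and $H_m$ is uniquely divisible for $m>0$. The torsion spectrum $\f_1\unit$ therefore has the same homotopy groups as its completion, and
\[ \pi_k\unit\cong H_k\oplus\textstyle\bigoplus_{q>0}\Ext^{q-k,2q}\otimes\KM\qquad(k>0). \]
The slices of $\kq$ are the $\Sigma^{4j,2j}\MZ$. Its slice differentials vanish rationally, so $\pi_k\kq$ is torsion free. Hence $\N_k$ is the second summand above. The relevant $\Ext$ groups are the $p$-parts of $\ZZ/240$ for $(k,q)=(3,4)$, of $\ZZ/504$ for $(5,6)$, and of $\ZZ/3$ for $(4,6)$ and $(5,8)$; see \cite{Rav} and the proof of Proposition \ref{prop:slices}. This agrees with both theorems.
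\end{proof}

From now on everything is localized at a prime $p$ invertible in $F$, and for odd $p$ we pass to plus parts. The case $p=2$, $F_0=\QQ$ is called \emph{wild}, and all other cases are called \emph{tame}.

We recall the following from \cite[Theorem 2.12]{RSO1} and \cite[\S2, Lemma 3.1, Theorem 4.1]{RSO2}. The slices are
\[ \s_q\unit\simeq\textstyle\bigvee_s\Sigma^{2q-s,q}\mathbf M\Ext^{s,2q},\qquad \s_*\kq\simeq\MZ[\eta,v]/(2\eta),\quad |v|=(4,2). \]
The unit map is an isomorphism on $\s_0$, $\s_1$ and $\pi_0$. It is onto on $\pi_1$, with kernel $\KM/24\cdot\nu$, and $\pi_1\unit\to H_1$ is onto. The first slice differential from the summand $\eta^q$ to the summand $\eta^{q+1}$ is $\Sq^2$. Here $\Sq^2\tau^m=\rho^2\tau^{m-1}$ for $m\equiv2,3\bmod4$, and $\Sq^2\tau^m=0$ otherwise.

Put $A=\tilde\f_2\kq$ and $B=\kq/A$. By \cite{Bslices}, there is a cofiber sequence
\begin{equation}\label{eq:A}
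\Sigma^{8,4}\kq\xrightarrow{\beta}A\to\Sigma^{4,2}\MZ,
\end{equation}
and $B$ has a filtration with layers $\tilde H\ZZ$, $\Sigma^{1,0}\MZ/2$ and $\Sigma^{2,1}\MZ/2$. The last two are generated by $\eta_\Top$ and $\eta\eta_\Top$. Moreover $\pi_0\tilde H\ZZ=\KMW$ and $\pi_m\tilde H\ZZ=H_m$ for $m>0$. The generator $\alpha\in\pi_{4,2}A$ is a symplectic space of rank two, so it maps to $2v$. Thus $\s_2B=\Sigma^{2,2}\MZ/2\vee\Sigma^{4,2}\MZ/2$.

Let $\bar B$ be the quotient of $B/\f_3B$ by the last summand, and put $E=\f_1\bar B$. The two slices of $E$ give exact sequences
\begin{equation}\label{eq:E}
0\to\bigl(\km\tau^m/\Sq^2(\km\tau^{m+1})\bigr)\eta^2\to\pi_mE\to\ker(\Sq^2|\km\tau^m)\,\eta\to0.
\end{equation}

\begin{lemma}\label{lem:Bbar}
The fiber of $B\to\bar B$ has homotopy only in degree zero, where it is $\eta^3\KMW$.
\end{lemma}
\begin{proof}
The fiber of $B\to\tilde H\ZZ$ maps to $E$. For degree reasons this map respects the two layers. It is $\tau$ on each of them, because $\eta_\Top$ and $\eta\eta_\Top$ are detected by $\tau\eta$ and $\tau\eta^2$. So it is bijective on $\pi_m$ for $m>0$, and the same follows for $B\to\bar B$. On $\pi_0$ the latter map is $\KMW\to\KMW/\eta^3$.
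\end{proof}

Let $r=3$ if $p=2$, and let $r$ be an odd primitive root modulo $p^2$ otherwise. Then $r^2-1$, $r^4-1$ and $r^6-1$ are unit multiples of $24$, $240$ and $504$. The Adams operation $\psi=\psi^r$ of \cite[\S3]{BHeta} is a ring endomorphism of $\kq$, compatible with the one on $\KGL$. It satisfies $\psi(\beta)=(1+\lambda)\beta$, where $\lambda=r^4-1$ for odd $p$, and
\begin{equation}\label{eq:lambda}
\lambda=36\h+8=40\h-(\rho\eta)^3\equiv80\bmod(\rho\eta)^3\qquad\text{for }p=2 .
\end{equation}
Note that $\eta^3$ acts trivially on an effective spectrum with trivial $\f_3$, such as $\bar B$.

Let $D$ be the fiber of $u$. Then $\Sigma D$ is $2$-effective and $2$-connective, hence very $2$-effective \cite{Bslices}. So $\psi-1$ factors as
\[ \kq\to\Sigma D\xrightarrow{\ \varphi\ }A\to\kq . \]
Let $j$ be the fiber of $\kq\to A$, and let $c$ be the fiber of $\unit\to j$. Equivalently, $c$ is the fiber of $\varphi\colon D\to\Sigma^{-1}A$.

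The functor $K\mapsto\MZ\otimes K$ is fully faithful on the derived category of abelian groups. Hence each spectrum $X$ just introduced has $\s_qX\simeq\bigvee_s\Sigma^{s,q}\mathbf M(\e_{s,q}X)$, where $\e_{s,q}X=\pi_{s,q}\s_qX$. By the \emph{$\alpha$-family} we mean the $\ZZ[\alpha_1]$-submodule of $\Ext$ generated by $\Ext^{0}$ and $\Ext^1$.

\begin{proposition}\label{prop:slices}
The map $\e_{*,*}c\to\Ext$ is injective, and its image is a complement to the $\alpha$-family. In each degree, $\e_{*,*}c$ is finite. In degrees at most $5$ it is $\ZZ/p$ in the bidegrees
\[ (6,4),\ (8,5),\ (9,6)\quad\text{if }p=2,\qquad\quad (10,6),\ (13,8)\quad\text{if }p=3, \]
and zero otherwise. Multiplication by $\eta$ maps $\e_{8,5}c$ onto $\e_{9,6}c$.
\end{proposition}
\begin{proof}
By \eqref{eq:A}, $\e_{*,*}A$ is the ideal $(2v,v^2)$ of $\e_{*,*}\kq$. Also $\psi(\eta^av^b)=r^{2b}\eta^av^b$. So $\e_{*,*}j$ consists of the classes $1$ and $\eta^av^b$ with $a>0$ in even degrees, and of the boundaries of $2v$ and of $\eta^av^b$ with $b\geq2$ in odd degrees. It is generated over $\ZZ[\eta]$ by $1$ and the groups $\e_{2q-1,q}j$. Their orders are the $p$-parts of $2$ for odd $q$, of $12$ for $q=2$, and of $r^q-1$ for even $q\geq4$. These are the orders of $\Ext^{1,2q}$ \cite{Rav}.

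For $q>0$, the Bockstein identifies $\e_{2q-1,q}X$ with $\e_{2q,q}(X\wedge\QQ/\ZZ)$ for $X=\unit$ and $X=j$. For $X=\unit$ this is the group of primitives in $\MU_{2q}\otimes\QQ/\ZZ$. The map $\unit\to\KGL$ induces the Todd genus on it, which is injective by the Hattori--Stong theorem. Since $\unit\to\KGL$ factors through $j$, the map $\Ext^{1,2q}\to\e_{2q-1,q}j$ is injective, hence bijective. As $2\alpha_1=\alpha_1\alpha_2=0$, the $\alpha$-family maps isomorphically onto $\e_{*,*}j$. This proves the first claim.

A class in $\Ext^{s,2q}$ of degree $m=q-s$ has stem $2m+s$. For odd $p$ the vanishing line $q\geq(p-1)s$ gives $s\leq m$. For $p=2$, Andrews and Miller \cite[Proposition 5.1]{AM} show that $\Ext$ agrees with its $\alpha_1$-localization in stems less than $5s-10$. They also show that this localization is spanned by the $\alpha$-family. So $\e_{*,*}c$ is confined to $s\leq(m+5)/2$. For $m\leq5$ only stems up to $15$ remain, and the tables in \cite[Appendix A3]{Rav} give $\beta_{2/2},\beta_2,\alpha_1\beta_2$ for $p=2$ and $\beta_1,\alpha_1\beta_1$ for $p=3$.
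\end{proof}

\begin{lemma}\label{lem:conv}
For each $k$ we have $\pi_k\f_qc=0$ for all large $q$, independently of $F$.
\end{lemma}
\begin{proof}
The analogous statement holds for $\unit/\eta$. Indeed, it is slice complete \cite[Theorem 3.50]{RSO1}, and the connectivity of its slices tends to infinity by the preceding proof. The statement holds for $\kq/\eta=\f_0\KGL$ \cite{ARO}, for $A/\eta$ by \eqref{eq:A}, and therefore for $c/\eta$.

So for large $q$, multiplication by $\eta$ is a bijection $\pi_k\f_qc\to\pi_k\f_{q+1}c$. By Proposition \ref{prop:slices} the canonical map $\pi_k\f_{q+1}c\to\pi_k\f_qc$ is bijective too. Thus $\eta$ is invertible on $\pi_k\f_qc$, and this module equals $\pi_kc[\eta^{-1}]$. For odd $p$ it vanishes because $\eta=0$. For $p=2$ it vanishes because $\unit[\eta^{-1}]\simeq j[\eta^{-1}]$ by \cite[Theorem 1.1]{BHeta}.
\end{proof}

Put $C=c/\f_7c$ for $p=2$, $C=c/\f_9c$ for $p=3$, and $C=0$ otherwise. Then $c\to C$ is bijective on $\pi_k$ for $k\leq5$. For $p=2$ the slices of $C$ are exactly the three listed in Proposition \ref{prop:slices}, since $\Ext^{s,2q}$ has degree at most $5$ when $s\geq1$ and $q\leq6$. For $p=3$ they are exactly the two listed there, by the same tables.

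\section{The slice filtration on the fiber of the unit map}

Let $T$ be the fiber of $\unit\to B$, so that $\Sigma^{-1}A\to D\to T$ is a cofiber sequence. Put $D'=\f_4D$, $G=\f_4T$ and $\Theta=(1+\lambda)\psi-1$. As $c$ is $4$-effective, we obtain cofiber sequences
\begin{equation}\label{eq:cof}
\begin{aligned}
&D'\to D\to\Sigma^{3,2}\MZ, &\qquad& c\to D'\xrightarrow{\varphi}\Sigma^{7,4}\kq,\\
&G\to T\to\Sigma^{3,2}\MZ/24, && \Sigma^{7,4}\kq\xrightarrow{\iota}D'\to G,
\end{aligned}
\end{equation}
with $\varphi\iota=\Theta$. Let $\N'_k$ be the image of $\pi_kD$ in $\pi_kT$. Then $\N_k$ is the image of $\N'_k$ in $\pi_k\unit$. We have to compute the boundary maps
\[ d\colon H_k(24)\to\pi_kG,\qquad \delta\colon\pi_{k+1}B\to\pi_kT . \]
The next lemma uses the notion of type from Definition \ref{def:type}.

\begin{lemma}\label{lem:types}
The spectra $B/\lambda$, $\f_1\unit$, $\f_2\unit$, $T$, $G$ have type at least $0,1,2,3,6$, respectively.
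\end{lemma}
\begin{proof}
The spectrum $c$ has type $\geq6$ by Proposition \ref{prop:slices} and Lemma \ref{lem:conv}. The map $\Theta$ preserves the very effective filtration of $\kq$, whose stages become arbitrarily connective. Since $\psi$ induces the identity on $B$, it acts on the layers $\Sigma^{8a,4a}B$ and $\Sigma^{8a+4,4a+2}\MZ$ by $(1+\lambda)^{a+1}-1$ and $r^{4a+6}-1$. These elements have nonzero rank. By Lemma \ref{lem:Bbar} the cofibers have type $\geq0$, and so has $\kq/\Theta$. Now use $c\to G\to\Sigma^{7,4}\kq/\Theta$, then \eqref{eq:cof}, and finally $T\to\f_q\unit\to\f_qB$ for $q=1,2$.
\end{proof}

\begin{lemma}\label{lem:adams}
Let $p=2$ and $0\neq x\in\km_a$ with $a\leq2$. Then $x\nu^3$ has motivic Adams filtration exactly $3$.
\end{lemma}
\begin{proof}
The element is represented by $xh_2^3$, where $h_2=[\xi_1^2]$. Dividing the dual Steenrod algebra by $\tau$ and all $\tau_j$ gives a map of Hopf algebroids to $(\km,\km[\xi_1,\xi_2,\dots])$. The cohomology of the target is $\km$ tensored with the classical Adams $E_2$-term, and $xh_2^3$ maps to $x\otimes h_1^3\neq0$.

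A differential hitting $xh_2^3$ would start in filtration $\leq1$, degree $4$ and stem $\geq8$. Filtering the cobar complex by the degree in $\km$ bounds this part of the $E_2$-term by $\km[\tau]\{1,h_0,h_1,\dots\}$; see \cite{DIadams}. In degree $4$ only $h_0,\dots,h_3$ contribute, and their stems are at most $7$.
\end{proof}

Let $p=2$. The class $\nu$ lifts to $D$ and $\pi_{7,4}A=0$, so $\nu^2$ lifts to the generator $a$ of $\pi_{6,4}c=\ZZ/2$. Extend it to $\bar a\colon\Sigma^{6,4}M_1\to c$. The relations $\h\rho=\h\eta=\h\nu^2=0$ hold over $\ZZ[\frac12]$ by \cite{DIhopf} and \cite[Lemma 5.1]{RSO2}. Over that ring choose $\tilde\tau\in\pi_{0,-1}M_1$ and $\tilde\eta\in\pi_{2,1}M_1$ with $\partial\tilde\tau=\rho$ and $\partial\tilde\eta=\eta$. Put
\[ \xi_0=\bar a\tilde\tau\in\pi_{6,3}c,\qquad b=\bar a\tilde\eta\in\pi_{8,5}c . \]

\begin{proposition}\label{prop:C}
For $p=2$, the class $b$ generates $\e_{8,5}c$, and $\eta b=\nu a$ and $\h b=0$. The slice filtration on $\pi_kC$ has the following quotients.
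\begin{center}
\begin{tabular}{llll}
\hline
$k$ & $\tau^{k-2}a$ & $\tau^{k-3}b$ & $\tau^{k-3}\eta b$\\ \hline
$3$ & $\km$ & $\km$ & $\km$\\
$4$ & $\km$ & $\km/\rho^3$ & $\km/\rho^2$\\
$5$ & $\km[\rho^3]$ & $\km[\rho^2]$ & $\km/\rho^2$
\end{tabular}
\end{center}
For $p=3$, the slice spectral sequence of $C$ collapses.
\end{proposition}
\begin{proof}
The case $p=3$ follows from Corollary \ref{cor:tame}. Let $p=2$.

The class of $b$ in $\Ext^{2,10}/\alpha_1\alpha_4$ does not depend on the extension of $\nu^2$ over $M_1$. The formula for the slices of $\unit$ holds over $\ZZ[\frac12]$, so this class can be computed over $\CC$. There $\pi_{8,5}c=\e_{8,5}c$, and $b$ realizes to an element of $\langle\nu^2,2,\eta\rangle$. This bracket does not contain zero \cite{Toda}. So $b$ generates $\e_{8,5}c$, and $\eta b$ generates $\pi_{9,6}c=\ZZ/2$. By Lemma \ref{lem:adams}, $\eta b=\nu a$.

Naturality for $b\colon\Sigma^{8,5}\unit\to c$ shows that $d^1=\Sq^2+x\Sq^1$ on the slice of $b$, with $x\in\km_1(F_0)$. We have $\s_1M_1=\Sigma^{1,1}\MZ/2\vee\Sigma^{2,1}\MZ/2$. By naturality for $i$ and $\partial$, the differential entering it has the form $(\Sq^2+y\Sq^1,\Sq^2\Sq^1)$. On this slice $\bar a$ induces $(t\Sq^1,1)$ with $t\in\ZZ/2$. So $d^1=\Sq^2\Sq^1+t\Sq^3$ on the slice of $a$. Now
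\[ 0=d^1d^1=x\Sq^3\Sq^1+t\Sq^2\Sq^3, \]
and the admissible form of $\Sq^2\Sq^3$ involves $\Sq^5$. Hence $t=0$ and $x=0$. In particular $\f_5C\simeq\Sigma^{7,4}E$, which gives $\h b=0$. The only nonzero $d^1$ on generators of degree $\leq6$ are
\[ \tau^3a\mapsto\rho^3\tau b,\qquad\tau^2b\mapsto\rho^2\tau\eta b,\qquad\tau^3b\mapsto\rho^2\tau^2\eta b. \]

It remains to see that $d^2=0$. This is clear from Lemma \ref{lem:types} if $F_0$ is finite, so let $F_0=\QQ$. The only nonzero candidate for $d^2(\tau^2a)$ is $\rho^4\eta b$, which has real realization $\eta_\Top^3\neq0$. The class $d^2(\tau^4a)$ lies in $(\km(\QQ)/\rho^2)_4=0$. For $\km[\rho^3]\tau^3a$, by \eqref{eq:ovv} it suffices to treat $\tau^3a$ over a field $L$ with $\rho^3=0$. Its differential lies in $(\km(L)/\rho^2)_4$, which embeds in $\km_4(L\langle2\rangle)$. There it comes from $\km_4(\QQ\langle2\rangle)=0$.
\end{proof}

An element of $\pi_{7,4}c$ has the form $xb+y\eta b$, and $\eta$ times it is $x\nu a$. Applying Lemma \ref{lem:adams} twice, we obtain for $p=2$:
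\begin{equation}\label{eq:filt}
\text{a nonzero element of $\pi_{7,4}c$ has Adams filtration $\leq3$ in $\pi_{7,4}\unit$.}
\end{equation}

\begin{proposition}\label{prop:split}
There are $\sigma\in\pi_{7,4}D'$ with $\varphi(\sigma)=1$ and a map $\ret\colon D'\to C$ which extends $c\to C$ and kills $\sigma$. For $k\leq5$ the map
\[ (\ret,\varphi)\colon\pi_kD'\to\pi_kC\oplus\pi_{k-3}\kq \]
is bijective, and it identifies $\iota$ with $(0,\Theta)$. For $p=2$ it induces a map $G\to C\vee\Sigma^{7,4}\kq/\Theta$ which is bijective on $\pi_k$ for $k\leq5$.
\end{proposition}
\begin{proof}
The class $\sigma$ exists because $\pi_{6,4}c$ injects into $\Ext$. The cofiber of $\Sigma^{7,4}\unit\vee c\to D'$ is $\Sigma^{8,4}D$, so the obstruction to $\ret$ is a map $\Sigma^{7,4}D\to C$. Once $\ret$ exists, $(\ret,\varphi)$ has the same fiber as $c\to C$.

Let $p=2$. The spectrum $\Sigma^{7,4}D$ is $6$-effective with sixth slice $\Sigma^{10,6}\MZ$, whereas $\f_6C=\Sigma^{9,6}\MZ/2$. So there are no nonzero maps to $C$ from $\Sigma^{7,4}D$ or from $\Sigma^{8,4}D$, and $\ret$ exists. The element $\iota(1)-\lambda\sigma$ lies in $\pi_{7,4}c$ and maps to $-\lambda\sigma\in\pi_{7,4}\unit$. By \eqref{eq:lambda} this image has Adams filtration $\geq4$. So $\iota(1)=\lambda\sigma$ by \eqref{eq:filt}. Thus $\ret\circ\iota$ vanishes on $\Sigma^{7,4}\unit$. It then factors through $\Sigma^{8,4}D$ and is zero.

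Let $p=3$. The cofiber of $\nu\colon\Sigma^{3,2}\unit\to D$ is $4$-effective, with fourth slice in stem $7$. As $\f_8C=\Sigma^{13,8}\MZ/3$, the obstruction is determined by its restriction along $\nu$. That restriction is $\pm\sigma\nu\in\pi_{10,6}c=\Ext^{2,12}$, and it vanishes because $\alpha_1\alpha_2=0$ \cite{Rav}. Since $\pi_{7,4}C=0$, the map $\ret\circ\iota$ again factors through $\Sigma^{8,4}D$. In degrees $\leq5$ the homotopy of this spectrum is $\pi_1D=\KM$, in which $\pi_2\kq$ has image $24\KM$. As $3\pi_{11,6}C=0$, this image maps to zero in $\pi_5C$.
\end{proof}

\begin{lemma}\label{lem:Theta}
The image of $\Theta$ is $240\,\pi_1\kq$ in $\pi_1\kq$, and $240\,u(\pi_2\unit)+504\,\KM\alpha$ in $\pi_2\kq$.
\end{lemma}
\begin{proof}
We have $\Theta=\lambda$ on the image of $u$, and $\Theta=r^6-1$ on $\KM\alpha$. By \cite[Theorem 2.6]{RSO2}, the image of $\f_3\kq$ is zero in $\pi_1\kq$ and is killed by $\rho^2$ in $\pi_2\kq$. So $\lambda$ acts as $r^4-1$ on both. The map $u$ is onto on $\pi_1$. Since $\pi_1T=\KM/24$ injects into $\pi_1\unit$, the map $\pi_2\unit\to\pi_2B$ is onto. Hence $\pi_2\kq=u(\pi_2\unit)+\KM\alpha$.
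\end{proof}

\begin{lemma}\label{lem:tame}
In the tame case $d=0$, and $\delta=0$ on $\pi_mB$ for $m\geq2$.
\end{lemma}
\begin{proof}
Corollary \ref{cor:tame} applies to $d$. It also applies to the boundary $\MZ\to\Sigma\f_1\unit$ reduced modulo $\h^N$ if $p=2$, and modulo $p^N$ if $p$ is odd; in the latter case $\f_1\unit=T$. For large $N$ this reduction is injective on $\pi_{m-1}\f_1\unit$. So $\pi_m\unit\to H_m$ is onto.

For odd $p$ we have $B=\MZ$, and we are done. For $p=2$ and finite $F_0$, the module $\pi_m\f_1B=\pi_mE$ is generated by one class of stem $1$ over $F_0$. Its boundary vanishes because $T$ has type $\geq3$.
\end{proof}

In the wild case we write $\pi_kX\rl$ for the colimit of the groups $\pi_{n+k,n}X(\QQ)$ along $\rho$. By \cite{Bret}, real realization identifies $\pi_k\unit\rl$ with $\pi_k^s$. Thus it is $\ZZ/8$ for $k=3$ and zero for $k=4$. The formula $\Sq^1\tau=\rho$ shows that $H_m\rl$ is $\ZZ/2$ for even $m$ and zero for odd $m$. So \cite[Proposition 2.5, Theorem 2.6]{RSO2} gives
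\begin{equation}\label{eq:kqrho}
\pi_1\kq\rl=\pi_2\kq\rl=0.
\end{equation}
On $\pi_0\kq\rl=\ZZ_{(2)}$ the element $\lambda$ acts as $8$. Let $\zeta\in\pi_{6,2}c(\QQ)$ be detected by $\tau^2a$. Propositions \ref{prop:C} and \ref{prop:split} now yield
\begin{equation}\label{eq:Grho}
\pi_1(B/\lambda)\rl=0,\qquad\pi_4G\rl=\ZZ/2\cdot\zeta,\qquad\pi_5G\rl=0 .
\end{equation}

\begin{lemma}\label{lem:e5}
In the wild case $\pi_5B\rl=0$, and there is a class $e_5\in\pi_{1,-4}\f_1\unit(\QQ)$ detected by $\tau^5\eta$. Its image generates $\pi_5\f_1B$.
\end{lemma}
\begin{proof}
By \eqref{eq:E}, $\pi_5\f_1B=\pi_5E$ is generated by a class $e$ over $\QQ$ detected by $\tau^5\eta$. The class $\rho\tau^6=\Sq^1\tau^7$ is integral, and the boundary of an integral lift is $\rho^3e$. So $\rho^3e=0$ in $\pi_5B$, which proves the first claim. The class $\delta(e)\in\pi_{0,-4}T(\QQ)$ is then $\rho$-torsion, hence zero by \eqref{eq:inj}. So $e$ lifts to $\f_1\unit$.
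\end{proof}

\begin{lemma}\label{lem:d}
In the wild case, the map $d\colon H_k(8)\to\pi_kG$ is as follows.
\begin{enumerate}[(1)]
\item It is zero for $k=2$ and $k=5$.
\item For $k=3$ it vanishes on integral classes. Its image consists of elements $u_0x$ with $x\in\KMW$ and $\h^3x=0$. Here $u_0\in\pi_{3,0}G(\QQ)$ maps to $\pm\h^3\omega$ for every lift $\omega\in\pi_{3,0}T(\QQ)$ of $\tau^2$.
\item For $k=4$ we have $d(\tau^4)=\rho^4\zeta$. The module $\pi_4C/\rho^4\zeta$ has filtration quotients $\km/\rho^4$, $\km/\rho^3$, $\km/\rho^2$. Moreover $\pi_5T\rl=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The topological Hopf map $\nu_\Top\in\pi_{3,0}\unit=\pi_{3,0}T$ has order $8$ over $\CC$, where this group is $H^{0,2}(\CC;\ZZ/8)$. So it lifts a generator, which we take as $\tau^2$, and $d=0$ for $k=2$. For $k=5$ apply Lemma \ref{lem:odd} to $d\circ\tau^4\colon\Sigma^{3,-2}M_3\to\Sigma G$. The resulting class lies in $\pi_{3,-2}G(\QQ)$, which vanishes by \eqref{eq:inj} and \eqref{eq:Grho}.

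(2) The map $d\circ\tau^2\colon\Sigma^{3,0}M_3\to\Sigma G$ vanishes on the bottom cell. So it equals $u_0\partial$, where $u_0$ maps to $\pm\h^3\omega$ for some lift $\omega$ of $\tau^2$. The choice of lift is irrelevant, since $\h$ kills $\pi_{3,0}G(\QQ)$ by \eqref{eq:inj}. Now use Lemma \ref{lem:odd}.

(3) Since $\pi_5B\rl=0=\pi_4^s$, we have $\pi_4T\rl=0$. So $\zeta$ is hit after inverting $\rho$. As $\tau^4$ generates $H_4(8)$, it follows from \eqref{eq:inj} and \eqref{eq:Grho} that $d(\tau^4)=\rho^4\zeta$ and that $\pi_5T\rl=0$.

The class $\rho^4\zeta$ is killed by $\h$, and by $\eta$ in view of Proposition \ref{prop:C} over $\QQ$. To identify the filtration quotients, we show that it is also killed by $\km[\rho^4]$. By \eqref{eq:ovv} it suffices to show that it vanishes over a field $L$ in which $\rho^4=0\in\km$. There it lies in the two lower filtration quotients, which inject under $L\subset L\langle3\rangle$. Over $L\langle3\rangle$ we have $\rho^3\in\h\KMW$, and so $\rho^4=0$ in $\KMW$.
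\end{proof}

\begin{lemma}\label{lem:kappa}
The boundary map $\kappa\colon H_m\to\pi_{m-3}\kq$ of \eqref{eq:A} is zero for $m\leq4$.
\end{lemma}
\begin{proof}
Let $\bar\kappa\colon\MZ\to\Sigma^{5,2}\bar B$ be the composite with $\kq\to\bar B$. The image of $\kappa$ is killed by $\eta$, and $\eta$ is injective on $\eta^3\KMW$. By Lemma \ref{lem:Bbar} it therefore suffices to treat $\bar\kappa$.

Equivariance for $\psi$ gives $r^2\bar\kappa=r^4\bar\kappa$. So $\bar\kappa$ lifts to $\Sigma^{4,2}\bar B/24$. This spectrum has type $\geq4$ and is killed by $24$, so the lift factors through $\MZ/24$. Corollary \ref{cor:tame} settles the tame case, and Lemma \ref{lem:odd} settles $m=3$.

For $m=4$ in the wild case, the generator $\tau^4$ of $H_4(8)$ maps to $\pi_{-5,-6}\bar B(\QQ)$. This group vanishes. Indeed, $H^{5,6}(\QQ)$ is $2$-locally zero, and $\rho^6\tau\eta$ and $\rho^7\tau\eta^2$ are hit by $\rho^4\tau^2$ and $\rho^5\tau^2\eta$.
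\end{proof}

\begin{proposition}\label{prop:Nprime}
The module $\N'_3$ is the preimage of $H_2/24$ in $\pi_3T$. The modules $\N'_4$ and $\N'_5$ have the descriptions asserted for $\N_4$ and $\N_5$ in Theorem \ref{thm:45}.
\end{proposition}
\begin{proof}
Let $3\leq k\leq5$. The obstruction to lifting $y\in H_{k-1}$ to $\pi_kD$ lies in $\pi_{k-1}D'$, and its image under $\varphi$ is $\kappa(y)=0$. By Proposition \ref{prop:split}, $\pi_{k-1}c$ injects into $\pi_{k-1}G$. So $y$ lifts if and only if $d(y)=0$. By Lemmas \ref{lem:tame} and \ref{lem:d} this is no condition for $k=3,4$, and it means $\rho^4\bar y=0$ for $k=5$. This identifies the image of $\N_k'$ in $H_{k-1}/24$.

Suppose that an element of $\pi_kD$ maps to $(r^2-1)y\in H_{k-1}$. By Lemma \ref{lem:kappa}, $y$ lifts to $\pi_{k+1}A$. Subtracting the boundary of a lift gives an element of $\pi_kD'$ with the same image in $\pi_kT$. So the kernel of $\N'_k\to H_{k-1}/24$ is the image of $\pi_kD'$. In $\pi_kG$ this image is $\pi_kC\oplus\pi_{k-3}\kq/\Theta$, which is all of $\pi_kG$ for $k=3$. Proposition \ref{prop:C} and Lemmas \ref{lem:Theta}, \ref{lem:tame} and \ref{lem:d} finish the proof.
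\end{proof}

By Lemma \ref{lem:tame}, Theorem \ref{thm:45} is now proved in the tame case. For the wild case we need the boundary $\theta\colon\MZ\to\Sigma\f_1\unit$ in even degrees. Put $\theta_N=\theta\wedge M_N$.

\begin{lemma}\label{lem:even}
In the wild case, let $m\in\{4,6\}$. There is $g_m\in\pi_{-1,-m}\f_1\unit(\QQ)$ with the following properties.
\begin{enumerate}[(1)]
\item Let $L$ be a totally real number field, $N\geq2$ and $t\in H^{0,m}(L;\ZZ/2^N)$. Then $\theta_N(t)=i(g_m)$ if $\bar t\neq0$, and $\theta_N(t)=0$ otherwise.
\item For $y\in H_m$ we have $\theta(y)=xg_m$ for some $x\in\KMW$ with $\bar y=\tau^m\bar x$.
\item The class $g_4$ maps to zero in $\pi_3E$, and $g_6=\rho^2e_5$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the image under $\f_1\unit\wedge M_N\to\s_1\unit\wedge M_N\to\s_1\unit$ the leading term, where the last map is the unique retraction. Leading terms are compatible with $M_N\to M_1$. For $N=1$ the leading term of $\theta_N$ is $\Sq^2$ plus a multiple of $\Sq^1$. So for $N\geq2$ the leading term of $\theta_N(t)$ is $\Sq^2\bar t$.

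An element of stem $-1$ over $L$ is determined by its leading term and its restrictions to the real places. Indeed, the fiber of the leading term map has type $\geq2$, and $\km_1(L)\to\prod\km_1(\RR)$ is onto.

Over $\RR$ there are compatible generators $\tau^m$ modulo all $2^N$. The map $M_{N'}\to M_N$ is $\h^{N'-N}$ on the top cell, and $\pi_k\f_1\unit$ is killed by a power of $\h$. So $\theta_N(\tau^m)=i(g_\RR)$ for a class $g_\RR$ independent of $N$. It is killed by $\eta$, since $\tau^m$ is, and by $\h$, since it vanishes over $\CC$. Hence $2g_\RR=0$.

Choose $g_m$ over $\QQ$ with leading term $\Sq^2\tau^m$ and real restriction $g_\RR$. This can be done by adding an element of $\pi_{-1,-m}\f_2\unit(\QQ)$ to $0$ or to $\rho^2e_5$. At each real place, $t$ is a multiple of $\tau^m$ whose parity is given by $\bar t$. This proves (1). For (2), take $N$ so large that $i$ is injective on $\pi_{m-1}\f_1\unit$, and apply Lemma \ref{lem:gen} and the projection formula.

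By Lemma \ref{lem:d}(3), $\pi_{-1,-6}T(\RR)=0$. So $\pi_{-1,-6}\f_1\unit(\RR)=\ZZ/2$ by \eqref{eq:E}, and we may take $g_6=\rho^2e_5$. The image of $g_4$ in $\pi_3E$ is $0$ or $\rho^3\tau^3\eta^2$. The latter class generates $\pi_3B\rl$, which maps onto $\pi_2A\rl=\ZZ/2$ by \eqref{eq:kqrho}. So it does not lift to $\kq$, and it is not the image of $g_4$.
\end{proof}

\section{The $3$-line}

We use the slices of $\unit$ over $S=\ZZ[\frac12]$, and the fact that $H^{2,w}(S;\ZZ/2)=\{0,\rho^2\tau^{w-2}\}$ for $w\geq2$.

\begin{lemma}\label{lem:C3}
Let $p=2$. After replacing $b$ by another generator of $\KMW_0b$, the module $\pi_3C$ is generated by $\xi_0$ and $b$ subject to
\[ \h\xi_0=\h b=\eta^2b=0,\qquad\eta\xi_0=\rho b. \]
\end{lemma}
\begin{proof}
The class $\xi_0$ is detected by $\tau a$. So $\h\xi_0=xb+y\eta b$ with coefficients of degrees $2$ and $3$ over $F_0$. Multiplying by $\eta$ shows that we may take $x=0$. Multiplying by $\rho$, which is injective on $\km_3(F_0)$, then shows $\h\xi_0=0$. Also $\eta^2b\in\pi_{10,7}C=0$.

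Over $S$ we have $\eta\tilde\tau=\pm\rho\tilde\eta+i\gamma$ with $\gamma\in\pi_{1,0}\unit(S)$. After subtracting a multiple of $\eta_\Top$, the class $\gamma$ lifts to $\f_2\unit$, and its $\alpha_2$-coordinate lies in $H^{2,2}(S;\ZZ/4)$. So over $F_0$ we have $\gamma\in\KMW_0\eta_\Top+z\nu$ with $\bar z\in\{0,\rho^2\}$. The relation $\eta_\Top\nu=\rho^2\nu^2$ of \cite[\S5]{RSO2} and \eqref{eq:filt} give $a\gamma\in\{0,\rho^2\eta b\}$. So $\eta\xi_0=\rho b$ after replacing $b$ by $\pm b$ or $\pm b+\rho\eta b$.

The module with these relations is filtered by three quotients of $\km$, generated by $\xi_0$, $b$ and $\eta b$. By Proposition \ref{prop:C} it maps isomorphically to $\pi_3C$.
\end{proof}

By Proposition \ref{prop:split}, $\pi_3G=\pi_3C\oplus(\KMW/\lambda)\sigma$. For $p=2$, we call the image of an element in the quotient $\km\tau a$ its $a$-coefficient.

\begin{lemma}\label{lem:etanu}
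In the wild case, the $a$-coefficient of $\eta\nu_\Top\in\pi_{4,1}T(\QQ)=\pi_{4,1}G(\QQ)$ is $0$ or $\rho^2$.
\end{lemma}
\begin{proof}
Over $S$, $\nu_\Top$ lifts to $\f_2\unit$, so $\eta\nu_\Top$ lifts to $\f_3\unit$. Its image in $\pi_{4,1}\s_3\unit=H^{1,2}(S;\ZZ/2)\alpha_3$ vanishes, because $d^1$ has the injective component $\tau$ there \cite[Lemma 3.1]{RSO2}. So it lifts to $\f_4\unit$ over $S$. Over $\QQ$, two lifts differ by the boundary of a class in $\pi_{5,1}\s_3\unit=\ZZ/2$, which is also defined over $S$. Hence the $\beta_{2/2}$-coordinate of every lift lies in $H^{2,3}(S;\ZZ/2)$. One such lift comes from $G\to\f_4\unit$.
\end{proof}

\begin{proposition}\label{prop:T3}
The module $\pi_3T$ is isomorphic to the localization of $\Pi$ under consideration.
\end{proposition}
\begin{proof}
The element $24+108\h$ is a unit multiple of $\lambda$. In the tame case $d=0$, so $\pi_3T$ is an extension of $\KM/24\cdot\tau^2$ by $\pi_3G$. Let $\omega$ lift $\tau^2$ over $F_0$. Then $24\omega=0$ and $\eta\omega=0$, by Lemma \ref{lem:types} and because $\eta=0$ for odd $p$. Also $\rho^2=0$. For $p=2$ put $\xi=\xi_0+\rho\sigma$ and $\varepsilon=b+\eta\sigma$; for odd $p$ put $\xi=\varepsilon=0$. This gives \eqref{eq:Pi}.

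Consider the wild case, and let $R\colon\pi_3T\rl\to\pi_3^s=\ZZ/8$ be real realization. Since $\eta^2\xi_0=\rho\nu^3$, and $\eta$ and $\nu$ realize to $\pm2$ and $\eta_\Top$, the class $R(\xi_0)$ is odd and $R(b)$ is even. The octonionic Hopf map \cite{DIhopf} lifts to $\pi_{7,4}G$ and realizes to a generator of $\pi_3^s$. Hence $R(\sigma)$ is odd. Choose
\[ \omega=\nu_\Top-m\rho^4\sigma\qquad\text{with }R(\omega)=0 . \]
Then $8\omega=0$, since $8\rho\sigma=\lambda\rho\sigma=0$. As $\h^3=8+(\rho\eta)^3$, the class of Lemma \ref{lem:d}(2) is $u_0=\pm(\rho\eta)^3\omega$. Its $a$-coefficient is zero, so $a$-coefficients are well defined on the image of $\pi_3G$ in $\pi_3T$.

Because $\pi_4^s=0$, the map $\delta$ identifies $\pi_4B\rl$ with $\ker R$. By \eqref{eq:E} and Lemma \ref{lem:even}, this group has three filtration quotients $\ZZ/2$, generated by $\tau^4$, $\tau^4\eta$ and $\tau^4\eta^2$. It is cyclic, since $2=-\rho\eta$ after inverting $\rho$. It is generated by $\omega$, because $\omega$ has nonzero image in $H_2(8)\rl=\ZZ/2$. The elements of $\ker R$ which come from $G$ are therefore the multiples of $\eta\omega$. One of them is $\xi_0$ minus a multiple of $\sigma$, and it has nonzero $a$-coefficient. By Lemma \ref{lem:etanu}, the $a$-coefficient of $\eta\omega$ is $\rho^2$.

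Since $\KMW_n(\QQ)$ is generated by $\rho^n$ for $n\geq3$, we get $\eta\omega=\rho^2\xi$ and $\eta\xi=\rho\varepsilon$ with
\[ \xi=\xi_0+m_1\rho\sigma+m_2\rho^2b,\qquad\varepsilon=b+m_1\eta\sigma+m_2\rho\eta b,\qquad m_1,m_2\in\ZZ_{(2)}. \]
From $R(\xi)=0$ we see that $m_1$ is odd. Replace $\sigma$ by $m_1\sigma$. Then all relations \eqref{eq:Pi} hold, and by Lemma \ref{lem:C3} those not involving $\omega$ present $\pi_3G$.

So $\Pi\to\pi_3T$ is onto, and it is bijective modulo the images of $\pi_3G$. By Lemma \ref{lem:d}(2), the kernel of $\pi_3G\to\pi_3T$ consists of elements $\rho^6\eta\varepsilon x$ with $\h^3x=0$. These already vanish in $\Pi$, where $\rho^6\eta\varepsilon=\h^3\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
By Propositions \ref{prop:Nprime} and \ref{prop:T3}, $\N_3'\cong\Pi'$. It remains to show $\delta(\pi_4B)=3J\rho^4\omega$. Both sides vanish in the tame case.

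In the wild case, $\pi_4\f_1B$ is generated by a class over $\QQ$ detected by $\tau^4\eta$. Its boundary has stem $0$, and it generates $2\ker R$ after inverting $\rho$. By \eqref{eq:inj} it is an odd multiple of $\rho^4\eta\omega$. So $\delta(\pi_4\f_1B)=(2,\eta)\rho^4\omega$.

By Lemma \ref{lem:even}(3), $g_4$ lifts to $\pi_{-1,-4}T(\QQ)$. Apply Lemma \ref{lem:even}(2) to an integral lift of $\rho\tau^4$. This shows that the lift of $g_4$ generates $\ker R$, so it is an odd multiple of $\rho^4\omega$. The same lemma now shows that every $y\in H_4$ lifts to $\pi_4B$, and that the boundary of a lift is $\tau^{-4}\bar y\cdot\rho^4\omega$ modulo $\delta(\pi_4\f_1B)$. Hence $\delta(\pi_4B)=J\rho^4\omega$.
\end{proof}

\section{The $4$-line}

In this section we are in the wild case. We show that $\delta$ vanishes on $\pi_5B$. To apply Lemma \ref{lem:odd}, we first pass to finite coefficients without losing any of $\pi_4T$. Put
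\[ P=\Sigma^{3,2}\MZ/8,\qquad Y=C\vee\Sigma^{7,4}B/\lambda . \]

\begin{lemma}\label{lem:Y}
There is a map $G\to Y$ which is bijective on $\pi_k$ for $k\leq4$. Multiplication by $\lambda$ is null on $Y$.
\end{lemma}
\begin{proof}
Since $\Theta-\lambda$ factors through $A$, there is a map $\kq/\Theta\to B/\lambda$ with $2$-connective fiber. Compose it with the map from Proposition \ref{prop:split}. The elements $\h$ and $\rho\eta$ are null on the three slices of $C$, so $\lambda=10\h^3-(\rho\eta)^3$ is null on $C$.

Write $\lambda=4\mu$. There is a composite $f\colon\unit/\lambda\to\unit/4\to\unit/\lambda$ which is $\mu$ on both cells. So $\mu-f=\gamma\partial$, where $\gamma\in\pi_{1,0}(\unit/\lambda)$ satisfies $\partial\gamma=\lambda x$ for some $x\in GW(\QQ)$. Then $\lambda^2x=0$, so $x$ has rank and signature zero. Hence $\h x=4x=0$ and $\partial\gamma=0$. Thus $\gamma$ comes from $\pi_{1,0}\unit$.

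As $4$ is null on $\unit/4$, we get $\lambda=4\gamma\partial$ on $\unit/\lambda$. This becomes null after smashing with the $\kq$-module $B$, because $2\pi_{1,0}\kq=0$.
\end{proof}

Choose a retraction $Y/\lambda\to Y$. Let $\hat T$ be the pushout of $G/\lambda\to T/\lambda$ along $G/\lambda\to Y/\lambda\to Y$. It has type $\geq3$, and there is a cofiber sequence
\begin{equation}\label{eq:That}
Y\to\hat T\to P\vee\Sigma P .
\end{equation}

\begin{lemma}\label{lem:That}
The map $\pi_4T\to\pi_4\hat T$ is injective.
\end{lemma}
\begin{proof}
The boundary of \eqref{eq:That} is $d$ on $P$, and it is the suspension of a map $\chi\colon P\to Y$ on $\Sigma P$. It suffices to show that $\chi$ vanishes on $\pi_4P=H_3(8)$.

Put $Z=\s_4C=\Sigma^{6,4}\MZ/2$. The fiber of $Y\to Z$ is $Y'=\f_5C\vee\Sigma^{7,4}B/\lambda$, which has type $\geq7$. Let $U$ be the pushout of $T$ along $G\to Z$; its slices are $P$ and $Z$. The element $18\h+4$ is null on $P$, and $2$ is null on $Z$. So $\lambda$ is null on $U$, and $U/\lambda\simeq U\vee\Sigma U$.

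There are no nonzero maps $\Sigma Y\to Z$, $\Sigma Z\to Z$ or $\Sigma P\to P$, as one sees on the lowest slices. Hence $\hat T/Y'$ is the pushout of $U/\lambda$ along the unique retraction $Z/\lambda\to Z$, and it splits as $U\vee\Sigma P$ compatibly with \eqref{eq:That}. So $\chi$ lifts to $Y'$.

Apply Lemma \ref{lem:odd} to $\chi\circ\tau^2\colon\Sigma^{3,0}M_3\to Y'$. It shows that $\chi(H_3(8))$ consists of multiples of one class in $\pi_{4,0}Y'(\QQ)$. The component of this class in $\Sigma^{7,4}B/\lambda$ vanishes by \eqref{eq:inj} and \eqref{eq:Grho}. The group $\pi_{4,0}\f_5C(\QQ)$ is generated by $\rho^4\tau b$ and $\rho^5\tau\eta b$, and it maps to zero in $C$ by Proposition \ref{prop:C}.
\end{proof}

\begin{lemma}\label{lem:t}
The map $\tau^4\colon\Sigma^{0,-4}M_4\to\MZ/16$ lifts to a map $t\colon\Sigma^{0,-4}M_4\to B/\lambda$. Let $\eta'\in\pi_{2,1}M_4(\QQ)$ satisfy $\partial\eta'=\eta$. Then the kernel of $\pi_5(B/\lambda)\to H_5(16)$ is generated by $i(e_5)$ and $t(\eta')$.
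\end{lemma}
\begin{proof}
The source has cells in degrees $4$ and $5$. By Lemma \ref{lem:Bbar} we may therefore replace $B$ by $\bar B$, on which $\lambda=5\h^4=80$. By Lemma \ref{lem:even}(1) and (3), the class $\tau^4$ lifts to $\bar B/\lambda$. The lift extends over $M_4$, because $\h^4=16$ is null on $\bar B/16$. The extension is the required $t$, since maps $\Sigma^{0,-4}M_4\to\MZ/16$ are determined on the bottom cell.

The kernel in question is the image of $\pi_5(\f_1B/\lambda)$. This module is an extension of $\pi_4E$ by $\pi_5E$. The module $\pi_5E$ is generated by $e_5$, and $\pi_4E$ by any class detected by $\tau^4\eta$. The class $t(\eta')$ has stem $2$, so it lifts to $\f_1B/\lambda$. We must show that the boundary of a lift is detected by $\tau^4\eta$.

This can be checked over $\CC$, where $\pi_{1,-3}E=\ZZ/2$. The complex realization of $B$ agrees with $ko$ through dimension $3$ \cite{ARO}. Up to a unit and a multiple of $i\eta\partial$, the realization of $t$ is the unit map modulo $16$. So $\partial t(\eta')$ realizes to $\eta\neq0$.
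\end{proof}

\begin{theorem}\label{thm:delta4}
The map $\delta\colon\pi_5B\to\pi_4T$ is zero.
\end{theorem}
\begin{proof}
Let $\hat\delta$ be the composite $B/\lambda\to\Sigma T/\lambda\to\Sigma\hat T$. Apply Lemma \ref{lem:odd} to $f=\hat\delta t$. We obtain a class $u_f\in\pi_{0,-4}\hat T(\QQ)$.

Let $\eta'$ be the lift given by that lemma for $z=0$ and $v=\eta$. Then $\hat\delta t(\eta')=\eta u_f$. This class maps to zero in $P\vee\Sigma P$, so it comes from $\pi_{1,-3}Y(\QQ)=\{0,\rho^5\zeta\}$. It vanishes in $\hat T$ by Lemma \ref{lem:d}(3). Also $\delta(e_5)=0$. By Lemma \ref{lem:t}, $\hat\delta$ vanishes on the kernel of $\pi_5(B/\lambda)\to H_5(16)$.

Now let $y\in\pi_5B$, and write its image in $H_5(16)$ as $\tau^4z$. This class is integral, so Lemma \ref{lem:odd} provides a lift $\tilde z$ of $z$ with $f(\tilde z)=0$. The difference $i(y)-t(\tilde z)$ lies in the kernel just considered. Hence $\hat\delta i(y)=0$, and $\delta(y)=0$ by Lemma \ref{lem:That}.
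\end{proof}

\section{The $5$-line}

We remain in the wild case.

\begin{lemma}\label{lem:g6}
The class $g_6=\rho^2e_5$ is killed by $\h$ and $\eta$. It vanishes over every field in which $\rho^2=0\in\km$.
\end{lemma}
\begin{proof}
Clearly $\h g_6=0$. By \eqref{eq:E}, $\eta g_6$ comes from $\pi_{0,-5}T(\QQ)$, which vanishes by Lemma \ref{lem:d}(3) and \eqref{eq:inj}.

For the last claim it suffices to treat $L=\QQ\langle2\rangle$. By Lemma \ref{lem:rho2}, $\rho^2=x\h^2$ with $x\in\KMW_2(L)$. Since $\h^2$ kills $\pi_5E$, the class $\h^2e_5$ comes from $T$. So $g_6$ comes from $\pi_{-1,-6}T(L)$, which vanishes because $\cd_2L=3$.
\end{proof}

\begin{theorem}\label{thm:delta5}
The map $\delta\colon\pi_6B\to\pi_5T$ is zero.
\end{theorem}
\begin{proof}
We show that $\pi_6\unit\to\pi_6B$ is onto. Let $y\in H_6$ be the image of an element of $\pi_6B$, and write $\bar y=\tau^6x$. Then $\Sq^2\bar y=0$, so $\rho^2x=0$. By Lemma \ref{lem:even}(2), $\theta(y)=xg_6$. This vanishes by \eqref{eq:ovv} and Lemma \ref{lem:g6}. So $y$ lifts to $\pi_6\unit$.

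It remains to lift $\pi_6\f_1B=\pi_6E$. The submodule in \eqref{eq:E} is generated by $\tau^6\eta^2$, which detects $\eta_\Top e_5$. By \eqref{eq:ovv}, the quotient is generated by transfers of multiples of $\tau^6\eta$ from fields with $\rho^2=0$. Over such a field $\theta_2(\tau^6)=i(g_6)=0$, so $\tau^6$ lifts to $\pi_{0,-6}M_2$. Composing with an extension $\Sigma^{1,1}M_2\to\f_1\unit$ of $\eta$ gives a class detected by $\tau^6\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:45}]
By Lemma \ref{lem:tame} and Theorems \ref{thm:delta4} and \ref{thm:delta5}, the map $\pi_kT\to\pi_k\unit$ is injective for $k=4,5$. So $\N_k\cong\N'_k$, and Proposition \ref{prop:Nprime} applies.
\end{proof}

\appendix
\section{Modules over Milnor-Witt $K$-theory}

\begin{definition}\label{def:type}
A spectrum $X$ over $F_0$ has \emph{type $\geq t$} if the following hold.
\begin{enumerate}[(i)]
\item Each $\pi_kX$ is killed by a power of $\h$ if $p=2$, and by a power of $p$ otherwise, independently of the field.
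\item $\pi_{s,w}X(L)=0$ for $s<t-\cd_pL$.
\item In the wild case, for every number field $L$ the map $\pi_{s,w}X(L)\to\prod_{L\to\RR}\pi_{s,w}X(\RR)$ is injective for $s\leq t-3$ and surjective for $s\leq t-2$. Moreover $\pi_{s,w}(X/\rho)(\RR)=0$ for $s<t$.
\end{enumerate}
\end{definition}

These conditions are stable under extensions. They hold for $X$ if they hold for approximations of $X$ with arbitrarily connective fiber. They hold for $\Sigma^{t,q}\MZ/p$, by the norm residue theorem and the Galois cohomology of number fields. They hold with $t=3$ for the homotopy module $\eta^3\KMW$, whose stem $s$ part is the power $I^{3-s}$ of the fundamental ideal. By (iii), $\rho$ is injective on $\pi_{s,w}X(\RR)$ for $s<t$, and
\begin{equation}\label{eq:inj}
\pi_{s,w}X(\QQ)\to\pi_{s-w}X\rl\ \text{ is injective for } s\leq t-3 .
\end{equation}

Let $L$ have characteristic zero, and let $L\langle r\rangle$ be the function field of the projective quadric defined by a sum of $2^{r-1}+1$ squares. Orlov, Vishik and Voevodsky \cite{OVV} prove that
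\begin{equation}\label{eq:ovv}
\textstyle\bigoplus_{L'}\km(L')\xrightarrow{\tr}\km(L)\xrightarrow{\rho^r}\km(L)\to\km(L\langle r\rangle)
\end{equation}
is exact, where $L'$ runs through the finite extensions with $\rho^r=0$. For $r=1$ it suffices to take $L'=L\otimes\QQ(\sqrt{-1})$. If $r\geq2$ and $\rho^r=0$ in $\km(L)$, then $L\langle r\rangle$ is purely transcendental over $L$, and restriction to it is injective on all homotopy groups. It follows that $\km/\rho^s$ injects under $L\subset L\langle r\rangle$ whenever $2\leq s\leq r$. Note also that $\cd_2\QQ\langle2\rangle=3$.

\begin{lemma}\label{lem:rho2}
If $\rho^2=0$ in $\km(L)$, then $\rho^2\in\h^2\KMW(L)$.
\end{lemma}
\begin{proof}
The image of $\rho^2$ in the Witt ring is zero, so we need $\{-1,-1\}\in4\KM_2(L)$. Write $\{-1,-1\}=2y$. Over $L(\sqrt{-1})$ the class $y$ is $2$-torsion. By \cite{Suslin} it has the form $\{-1,z\}$ there, so it is divisible by $2$. By \eqref{eq:ovv}, $y=\{-1,z'\}+2y'$ over $L$. Hence $\{-1,-1\}=4y'$.
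\end{proof}

Generation statements of the following kind are known; compare \cite{DCF}.

\begin{lemma}\label{lem:gen}
Suppose that the absolute Galois group of $F_0$ acts on $\mu_{p^N}^{\otimes m}$ through a cyclic quotient $\Gamma$. Then $H_m(p^N)$ is generated by the classes $\tr_{L\otimes F/F}(xt)$, where $L$ is the fixed field of a subgroup of $\Gamma$, $t\in H^{0,m}(L;\ZZ/p^N)$ and $x\in\KM(L\otimes F)$.
\end{lemma}
\begin{proof}
Choose a permutation lattice $Q$ and a map $Q\to\mu_{p^N}^{\otimes m}$ which is onto on the invariants of every subgroup of $\Gamma$. Its kernel $Q'$ has trivial $H^1$ on all subgroups. As $\Gamma$ is cyclic, $Q'$ is a summand of a permutation lattice \cite{EM}. So $H^{n+1}_{\text{\'et}}(F,Q'\otimes\ZZ(n))=0$ by the motivic Hilbert theorem 90 \cite{Voe}. Hence $H^n_{\text{\'et}}(F,Q\otimes\ZZ(n))$, which is a sum of groups $\KM_n(L\otimes F)$, maps onto $H^{n,n+m}(F;\ZZ/p^N)$.
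\end{proof}

The hypothesis always holds in the tame case. In the wild case it holds for even $m$, with totally real fields $L$.

\begin{corollary}\label{cor:tame}
In the tame case, a map $\MZ/p^N\to X$ induces zero on homotopy groups if $X$ has type $\geq\cd_pF_0+1$. Here $\cd_pF_0$ is $1$ for finite $F_0$ and $2$ for $F_0=\QQ$.
\end{corollary}
\begin{proof}
The classes $t$ of Lemma \ref{lem:gen} map to $\pi_{0,-m}X(L)=0$.
\end{proof}

Finally, consider odd twists in the wild case. There are generators $\tau^2\in H^{0,2}(\QQ;\ZZ/8)$ and $\tau^4\in H^{0,4}(\QQ;\ZZ/16)$. Multiplication by such a generator $\tau^m$ modulo $2^N$ is a bijection $H_a(2^N)\to H_{a+m}(2^N)$ for $a\geq0$. We also write $\tau^m$ for the composite $\Sigma^{0,-m}M_N\to\Sigma^{0,-m}\MZ/2^N\to\MZ/2^N$.

\begin{lemma}\label{lem:odd}
In the wild case, let $N\geq2$ and let $f\colon M_N\to X$ be a map to a spectrum of type $\geq4$. There is a class $u_f\in\pi_{1,0}X(\QQ)$ with the following property. Let $z\in H_1(2^N)$, and let $v\in\KMW$ lift its Bockstein $\partial z\in\KM$. Then $z$ has a lift $\tilde z\in\pi_1M_N$, independent of $f$, with
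\[ \partial\tilde z=v,\qquad f(\tilde z)=u_fv . \]
If $\tau^mz$ is integral for one of the generators $\tau^m$ above, then $v$ can be chosen so that $f(\tilde z)=0$.
\end{lemma}
\begin{proof}
Let $\tr$ denote the transfer from $F\otimes\QQ(\sqrt{-1})$ to $F$; note that $\tr(1)=\h$. The ideal $\h\KMW$ injects into $\KM$, so $\h^Nv=0$. Choose $\tilde z$ with $\partial\tilde z=v$. Since $\pi_1\unit\to H_1$ is onto, we may assume that $\tilde z$ lifts $z$.

Write $\bar z=\tau x$. Then $\rho x=\Sq^1\bar z=0$, because $N\geq2$. So $x$ is the reduction of $\tr(x')$ for some $x'$ in Milnor-Witt $K$-theory. Let $\pr\colon M_N\to M_1$ be the identity on the bottom cell and $\h^{N-1}$ on the top cell. Consider
\[ \Delta=\pr(\tilde z)-\tilde\tau\tr(x')\in\pi_1M_1 . \]
It maps to zero in $H_1(2)$, so $\partial\Delta$ maps to zero in $\KM$. On the other hand $\partial\Delta=\h^{N-1}v-\rho\tr(x')$ lies in $\h\KMW$, because $\rho=\h[\sqrt{-1}]$ over $\QQ(\sqrt{-1})$. So $\partial\Delta=0$, and $\Delta=i(y)$ for some $y\in\pi_1\unit$ with image in $2H_1$. Changing $y$ by a multiple of $\h$, we may assume that this image is zero. After replacing $\tilde z$ by $\tilde z-i(y)$, we have $\pr(\tilde z)=\tilde\tau\tr(x')$.

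Over $\QQ(\sqrt{-1})$ the homotopy groups of $X$ vanish in stems $\leq1$. By the projection formula, every class of such a stem over $\QQ$ is killed by all transfers, and in particular by $\h$. So the restriction of $f$ to the bottom cell extends to a map $f'\colon M_1\to X$, and $f=f'\pr+u_f\partial$ for some $u_f$. Therefore
\[ f(\tilde z)=f'(\tilde\tau)\tr(x')+u_fv=u_fv . \]

If $\tau^mz$ is integral, its mod $2^N$ Bockstein vanishes. By the Leibniz rule, $\tau^m\overline{\partial z}$ is then a multiple of $\bar z$, so it is killed by $\rho$. By \eqref{eq:ovv}, $\partial z$ is a transfer modulo $2$, hence a transfer. So we may take $v$ to be a transfer, and then $u_fv=0$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}
\bibitem{ARO} A. Ananyevskiy, O. R\"ondigs, P. A. {\O}stv{\ae}r, On very effective hermitian $K$-theory, Math. Z. 294 (2020).
\bibitem{AM} M. Andrews, H. Miller, Inverting the Hopf map, J. Topol. 10 (2017).
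\bibitem{Bslices} T. Bachmann, The generalized slices of Hermitian $K$-theory, J. Topol. 10 (2017).
\bibitem{Bret} T. Bachmann, Motivic and real \'etale stable homotopy theory, Compos. Math. 154 (2018).
\bibitem{BBX} T. Bachmann, R. Burklund, Z. Xu, Motivic stable stems and Galois approximations of cellular motivic categories, arXiv:2503.12060.
\bibitem{BHeta} T. Bachmann, M. J. Hopkins, $\eta$-periodic motivic stable homotopy theory over fields, arXiv:2005.06778.
\bibitem{BHchar} T. Bachmann, M. J. Hopkins, Motivic Eilenberg--Mac Lane spaces at the characteristic, arXiv:2611.02320.
\bibitem{BI} E. Belmont, D. C. Isaksen, $\RR$-motivic stable stems, J. Topol. 15 (2022).
\bibitem{DCF} C. De Clercq, M. Florence, Lifting theorems and smooth profinite groups, preprint (2017).
\bibitem{DIadams} D. Dugger, D. C. Isaksen, The motivic Adams spectral sequence, Geom. Topol. 14 (2010).
\bibitem{DIhopf} D. Dugger, D. C. Isaksen, Motivic Hopf elements and relations, New York J. Math. 19 (2013).
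\bibitem{DIreal} D. Dugger, D. C. Isaksen, Low-dimensional Milnor-Witt stems over $\RR$, Ann. K-Theory 2 (2017).
\bibitem{EM} S. Endo, T. Miyata, On a classification of the function fields of algebraic tori, Nagoya Math. J. 56 (1975).
\bibitem{GL} T. Geisser, M. Levine, The $K$-theory of fields in characteristic $p$, Invent. Math. 139 (2000).
\bibitem{HKO} M. Hoyois, S. Kelly, P. A. {\O}stv{\ae}r, The motivic Steenrod algebra in positive characteristic, J. Eur. Math. Soc. 19 (2017).
\bibitem{Morel} F. Morel, $\mathbb A^1$-algebraic topology over a field, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem{OVV} D. Orlov, A. Vishik, V. Voevodsky, An exact sequence for $K^M_*/2$ with applications to quadratic forms, Ann. of Math. 165 (2007).
\bibitem{Rav} D. C. Ravenel, Complex cobordism and stable homotopy groups of spheres, Academic Press, 1986.
\bibitem{RSO1} O. R\"ondigs, M. Spitzweck, P. A. {\O}stv{\ae}r, The first stable homotopy groups of motivic spheres, Ann. of Math. 189 (2019).
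\bibitem{RSO2} O. R\"ondigs, M. Spitzweck, P. A. {\O}stv{\ae}r, The second stable homotopy groups of motivic spheres, arXiv:2103.17116, version dated April 1, 2021.
\bibitem{Suslin} A. A. Suslin, Torsion in $K_2$ of fields, $K$-Theory 1 (1987).
\bibitem{Toda} H. Toda, Composition methods in homotopy groups of spheres, Ann. of Math. Studies 49, 1962.
\bibitem{Voe} V. Voevodsky, On motivic cohomology with $\mathbf Z/l$-coefficients, Ann. of Math. 174 (2011).
\bibitem{WO} G. M. Wilson, P. A. {\O}stv{\ae}r, Two-complete stable motivic stems over finite fields, Algebr. Geom. Topol. 17 (2017).
\end{thebibliography}
\end{small}
\end{document}
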